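\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\pf}{\noindent{\bf Proof\ \ }}
\newcommand{\finpf}{\hfill$\Box$\bigskip}

\begin{document}
\title{Riesz energies and the Morse property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nondegeneracy of equilibria is a standard hypothesis in the study of repelling charges on a sphere, and of central configurations in celestial mechanics. We prove that, for every $N$, the Riesz $s$-energy of $N$ equal charges on the two-sphere is a Morse function modulo rotations for all but finitely many exponents $s>0$. The same is true of the planar $N$-body potential, for any prescribed positive masses. Both results follow from one general fact: on an algebraic manifold in the positive orthant, a weighted sum of $p$th powers is a Morse function for all but finitely many $p$. The proof combines a rank bound for the linearized first-order conditions with Ax's transcendence theorem.
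\end{abstract}
\medskip

\noindent{\bf Key words:} Riesz energy, Thomson problem, central configuration, Morse function, Ax--Schanuel theorem, o-minimality
\medskip

\noindent{\bf AMS 2020 Subject Classification:} 31C20, 70F10, 58E05, 90C31, 03C64

\section{Introduction}
Several classical equilibrium problems concern particles interacting through an inverse power of distance. Equal charges at distinct points $q_1,\ldots,q_N$ of the unit sphere in $\R^3$ have the {\em Riesz energy}
\[
E_s(q) ~=~ \sum_{i<j} |q_i-q_j|^{-s}.
\]
The case $s=1$ is Thomson's problem, and the limit $s\to 0$ underlies Smale's seventh problem \cite{BHS,Smale}. If instead we weight the terms by products of masses, and work in the plane with a fixed moment of inertia, then the critical points are the {\em central configurations}. For $s=1$ these are the subject of Smale's sixth problem.

Rotations preserve both functions, so the Hessian at a critical point always annihilates the infinitesimal rotations. When it annihilates nothing else, the critical point is {\em nondegenerate}, and when all critical points are nondegenerate, the function is {\em Morse}. Continuation in $s$, Morse-theoretic counting, and computer-assisted classification all depend on this property. It can fail: Chazy postulated it for central configurations (see \cite[Problem 5]{ACS}), and Palmore found a counterexample \cite{Palmore}. The question is whether failure is rare when the particles are prescribed and only the exponent varies. We prove that it is:
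\begin{quote}
{\em For every $N$, the energy $E_s$ is Morse for all but finitely many $s>0$.}
\end{quote}
The same conclusion holds for planar central configurations, for each choice of positive masses.

Taking the squared distances as variables leads to a common model for the two problems. We have a manifold $M$ of positive vectors, defined by polynomials, and on it we study a weighted sum of $p$th powers of the coordinates. For a small illustration, restrict $x_1^p+x_2^p$ to the arc $x_1^2+x_2^2=2$. By symmetry the point $(1,1)$ is critical for every $p\ne0$. It is degenerate just when $p=2$.

Earlier work on the sphere is largely numerical or confined to small $N$. Bifurcation diagrams in $s$ go back to \cite{MKS}, and the lack of a rigorous bifurcation analysis is noted in \cite{NBK}. Three points on a circle are analyzed in \cite{KY}, but for five points on the sphere even the list of equilibria is an open problem \cite{DM}. For Newtonian central configurations in the plane, finiteness is known for four bodies \cite{HM}, for five bodies with generic masses \cite{AK}, and, by a recent preprint, for any number of bodies with generic masses \cite{generic}. Up to seven equal masses have been classified by computer \cite{MZ}. When the exponent varies, the Morse-theoretic estimates of \cite{Hampton} assume nondegeneracy, and the bounds of \cite{NWW} count only the nondegenerate configurations. We know of no earlier proof that, for general $N$ and equal charges or masses, even one positive exponent gives a Morse function.

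The usual route to generic nondegeneracy is Sard's theorem, as in \cite{DIL}. One introduces enough parameters to make the graph of the first-order conditions a manifold, and then projects that graph onto the parameters. A single exponent is not enough. In our illustration the graph has two branches crossing at $p=2$, and in general a change of exponent exerts no force in a direction that breaks a symmetry. We therefore compute a different rank. The first-order conditions are polynomial equations in the point $x$ and the terms $y_i$ of the sum, and in this form they do not mention $p$. Along a curve of critical points, we compare the linearization of these equations with the lower bound on transcendence degree given by Ax's theorem \cite{Ax}. The comparison shows that $p$ is algebraically independent of $(x,y)$. Since the Hessian is a positive definite matrix times $p$, plus a matrix depending only on $(x,y)$, it cannot stay singular. The device of applying Ax's theorem along definable curves appears in \cite{KZ}, and related transcendence results for powers appear in \cite{BKW}.

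The exponent alone thus removes all degeneracy, without disturbing any symmetry. The method does not locate the exceptional exponents, and in particular does not decide whether $s=1$ is among them. In higher dimensions it proves nondegeneracy only within the span of each configuration.

\section{Power sums on manifolds} \label{power}
We denote the open positive orthant by $\R^n_{++}$.

\begin{defn}[Algebraic manifolds]
{\rm
A semi-algebraic set $M\subset\R^n_{++}$ is an {\em algebraic manifold} if, around each of its points, it coincides with the zero set of a polynomial map $P\colon\R^n\to\R^r$ whose derivative at that point is surjective.
}
\end{defn}

Given weights $c\in\R^n_{++}$ and an exponent $p\ne0$, we study the restriction to $M$ of the {\em power sum}
\[
f_p(x) ~=~ \frac1p\sum_{i=1}^n c_ix_i^p .
\]
It is convenient to use the coordinates $u_i=\log x_i$. The corresponding partial derivatives $\partial_i=x_i\,\partial/\partial x_i$ commute and map polynomials to polynomials. The gradient of $f_p$ in these coordinates is the positive vector $y$ with entries
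\[
y_i ~=~ c_ix_i^p .
\]
For a local defining map $P$, consider the $r\times n$ matrix $R(x)=\big(\partial_iP_\alpha(x)\big)$. It has rank $r$, and its null space is the tangent space to $M$ in the coordinates $u$. A point $x$ is therefore critical exactly when some multiplier $\nu\in\R^r$, necessarily unique, satisfies
\begin{equation} \label{first}
P(x)=0 \qquad\mbox{and}\qquad y=R(x)^T\nu .
\end{equation}
The Hessian of $f_p|_M$ at such a point is the restriction to the null space of $R(x)$ of the symmetric matrix
\begin{equation} \label{hessian}
p\Diag(y)-B, \qquad\mbox{where}\quad B_{ij}=\sum_{\alpha=1}^r\nu_\alpha\,\partial_i\partial_jP_\alpha(x).
\end{equation}
The critical point is {\em nondegenerate} when this restricted form is nonsingular.

\section{Derivations and definability} \label{tools}
Fix an open interval $J\subset\R$. We denote by $\F$ the field of fractions of the ring of real-analytic functions on $J$, and by $p\in\F$ the identity function. Differentiation $a\mapsto a'$ maps $\F$ to itself, and its field of constants is $\R$. All transcendence degrees are over $\R$.

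Consider a subfield $L\subset\F$ that is finitely generated over $\R$. A {\em derivation} is an $\R$-linear map $D\colon L\to\F$ obeying the product rule. The derivations form a vector space $\Der L$ over $\F$, of dimension $\trdeg L$. A derivation vanishing on a subfield $K\subset L$ also vanishes on each element of $L$ that is algebraic over $K$.

We use the following case of \cite[Theorem 3]{Ax}.

\begin{thm}[Ax] \label{ax}
Let $a_1,\ldots,a_\ell$ be real-analytic functions on $J$, with $\ell\ge1$, that are linearly independent over $\Q$ modulo constants. Then
\[
\trdeg\,\R\big(a_1,\ldots,a_\ell,e^{a_1},\ldots,e^{a_\ell}\big) ~\ge~ \ell+1 .
\]
\end{thm}

We call a set {\em definable} if it is definable, with parameters, in the ordered real field with the exponential function. This structure is o-minimal \cite{Wilkie} and has analytic cell decomposition \cite{vdDM}. We need three standard consequences \cite{vdD}.
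\begin{enumerate}
\item[(a)]
Discrete definable sets are finite. In a definable family of finite sets, the cardinalities are bounded.
\item[(b)]
If a definable set $Z\subset\R\times\R^n$ has infinite projection onto $\R$, then $Z$ contains the graph of an analytic map defined on an open interval.
\item[(c)]
If all but finitely many fibers of that projection are finite, then finitely many points divide $\R$ into open intervals, over each of which $Z$ is a finite disjoint union of graphs of analytic maps.
\end{enumerate}

\section{Curves of critical points}
Our main estimate is a piece of linear algebra over the field $\F$. Given positive analytic functions $y_1,\ldots,y_n$ on $J$, we define a symmetric bilinear form on $\F^n$ by
\[
\ip{a}{b} ~=~ \sum_{i=1}^n y_ia_ib_i .
\]
The functions involved are real-valued, so $\ip{a}{a}=0$ implies $a=0$.

\begin{lem}[Rank bound] \label{rank}
Consider a subspace $T\subset\F^n$, a symmetric $n\times n$ matrix $B$ over $\F$, and a subspace $V\subset\F^n\times\F^n$ defined by linear equations with constant coefficients. Then the subspaces
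\begin{eqnarray*}
S &=& \big\{(\lambda,\mu)\in V : \lambda\in T,~\mbox{and}~\ip{\mu}{v}=v^TB\lambda~\mbox{for all}~v\in T\big\} \\
W &=& \big\{w\in\F^n : (w,pw)\in V\big\}
\end{eqnarray*}
satisfy $\dim S+\dim W\le\dim V$.
\end{lem}

\pf
Define a linear map $\eta\colon V\to\F^n$ by $\eta(\lambda,\mu)=\mu-p\lambda$. Its null space is isomorphic to $W$, so
\[
\dim\eta(V) ~=~ \dim V-\dim W .
\]
Since the equations defining $V$ have constant coefficients, $V$ is closed under differentiation. For any $w\in W$ we deduce $(w',pw'+w)\in V$, and $\eta$ maps this pair to $w$. Hence $W\subset\eta(V)$.

The null space of the restriction $\eta|_S$ is isomorphic to
\[
W_0 ~=~ \{w\in W : (w,pw)\in S\}.
\]
Consider any $w\in W_0$ and $(\lambda,\mu)\in S$. Both $w$ and $\lambda$ lie in $T$, so each is a test vector in the equation satisfied by the other. Using the symmetry of $B$, we obtain
\[
\ip{\mu}{w} ~=~ w^TB\lambda ~=~ \lambda^TBw ~=~ \ip{pw}{\lambda},
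\]
or in other words $\ip{\eta(\lambda,\mu)}{w}=0$. Thus $\eta(S)$ is orthogonal to $W_0$, and consequently $\eta(S)\cap W_0=\{0\}$. Both of these subspaces lie in $\eta(V)$, so
\[
\dim S ~=~ \dim\eta(S)+\dim W_0 ~\le~ \dim\eta(V),
\]
as required.
\finpf

We now return to an algebraic manifold $M$ and weights $c$. Consider an analytic curve $x\colon J\to M$, where $0\notin J$, such that $x(p)$ is a critical point of $f_p|_M$ for every $p\in J$. After shrinking $J$, we can assume that a single polynomial map $P$ defines $M$ around every point of the curve, and that some fixed $r\times r$ minor of $R(x(p))$ never vanishes. We regard
\[
x_i, \qquad u_i=\log x_i, \qquad y_i=c_ie^{pu_i}
\]
as elements of $\F$, and we define the field
\[
K ~=~ \R(x_1,\ldots,x_n,y_1,\ldots,y_n).
\]
By Cramer's rule, the multiplier $\nu$ in (\ref{first}) has entries in $K$, and hence so does the matrix $B$ in (\ref{hessian}).

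\begin{thm}[Independence of the exponent] \label{independent}
The function $p$ is transcendental over the field $K$.
\end{thm}

\pf
Let $L=K(p,u_1,\ldots,u_n)$. Call a pair of integer vectors $(a,b)$ a {\em relation} when the function $a^Tu+b^T(pu)$ is constant, and define
\[
V ~=~ \big\{(\lambda,\mu)\in\F^n\times\F^n : a^T\lambda+b^T\mu=0~\mbox{for every relation}~(a,b)\big\}.
\]
The number $\ell=\dim V$ is the dimension over $\Q$ of the span of the $2n$ functions $u_i$ and $pu_i$, modulo constants. These functions lie in $L$, and so do their exponentials $x_i$ and $y_i/c_i$. Theorem \ref{ax} therefore shows $\trdeg L\ge\ell+1$. (If $\ell=0$, this inequality holds simply because $p\in L$.) The subspace
\[
\Delta ~=~ \{D\in\Der L : Dp=0\}
\]
has codimension at most one, so
\begin{equation} \label{lower}
\dim\Delta ~\ge~ \ell .
\end{equation}

Let $T\subset\F^n$ be the null space of the matrix $R(x)$, and define the subspaces $S$ and $W$ as in Lemma \ref{rank}. To each derivation $D\in\Der L$ we associate the pair $\sigma(D)=(\lambda,\mu)$, where
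\[
\lambda_i=\frac{Dx_i}{x_i} \qquad\mbox{and}\qquad \mu_i=\frac{Dy_i}{y_i}.
\]
We claim $\sigma(D)\in S$. For any relation $(a,b)$, exponentiating shows that the product $\prod_i x_i^{a_i}y_i^{b_i}$ is a nonzero constant. Applying $D$ gives $a^T\lambda+b^T\mu=0$, so $(\lambda,\mu)\in V$. Applying $D$ to the polynomial identities (\ref{first}) gives
\[
R(x)\lambda=0 \qquad\mbox{and}\qquad \Diag(y)\mu=R(x)^TD\nu+B\lambda .
\]
The first equation says $\lambda\in T$. Multiplying the second by $v^T$, for any $v\in T$, gives $\ip{\mu}{v}=v^TB\lambda$, and the claim follows.

Suppose furthermore $D\in\Delta$. For any relation $(a,b)$, applying $D$ to the constant $a^Tu+b^T(pu)$ gives $a^TDu+b^T(pDu)=0$, so $Du\in W$. We thus have an $\F$-linear map
\[
\Delta\to S\times W, \qquad D\mapsto\big(\sigma(D),Du\big).
\]
This map is injective, because $L$ is generated by $p$ and the entries of $x$, $y$ and $u$. By Lemma \ref{rank} its target has dimension at most $\ell$, so by (\ref{lower}) it is also surjective. In particular, $\sigma(\Delta)=S$.

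Ordinary differentiation, restricted to $L$, is a derivation $D_0$ with $D_0p=1$. Since $\sigma(D_0)\in S$, some derivation $D_1\in\Delta$ satisfies $\sigma(D_1)=\sigma(D_0)$. The derivation $D_0-D_1$ vanishes on $K$ but takes the value $1$ at $p$. Hence $p$ is not algebraic over $K$.
\finpf

\section{The Morse property}
We can now prove the general result.

\begin{thm}[Power sums] \label{main}
Consider an algebraic manifold $M\subset\R^n_{++}$ and weights $c\in\R^n_{++}$. For all but finitely many exponents $p\ne0$, the function $f_p|_M$ has only finitely many critical points, and all of them are nondegenerate. The number of exceptional exponents is bounded independently of $c$, and also independently of $M$ when $M$ ranges over a semi-algebraic family of algebraic manifolds.
\end{thm}

\pf
Let $Z$ be the set of pairs $(p,x)$ such that $p\ne0$ and $x$ is a degenerate critical point of $f_p|_M$. The manifold $M$ is semi-algebraic and the function $(c,p,x)\mapsto f_p(x)$ is definable. Criticality and degeneracy are expressible by first-order formulas, so $Z$ is definable, uniformly in $c$ and in the parameters of $M$.

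Suppose that infinitely many exponents occur in $Z$. By property (b) of Section \ref{tools}, there is an analytic curve $x\colon J\to M$ of degenerate critical points. We shrink $J$ as in the previous section. Using the nonvanishing minor of $R(x)$, Cramer's rule provides a matrix $C$, with analytic entries belonging to $K$, whose columns form a basis for the null space of $R(x(p))$ at every $p\in J$. Consider the polynomial
\[
\chi(t) ~=~ \det\Big(t\,C^T\Diag(y)C-C^TBC\Big) ~\in~ K[t].
\]
Its leading coefficient $\det\big(C^T\Diag(y)C\big)$ is a positive function, so $\chi$ is not the zero polynomial. On the other hand, by (\ref{hessian}), degeneracy along the curve means $\chi(p)=0$ in $\F$. This contradicts Theorem \ref{independent}.

Hence only finitely many exponents occur in $Z$. For every other exponent the critical points are nondegenerate, so they form a discrete definable set. The remaining assertions follow from property (a).
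\finpf

In particular, there are only finitely many bifurcations as the exponent varies.

\begin{cor}[Branches] \label{branches}
Finitely many exponents divide $\R\setminus\{0\}$ into open intervals, over each of which the critical points of $f_p|_M$ form finitely many disjoint analytic curves. Along each curve the critical points are nondegenerate and have constant Morse index.
\end{cor}

\pf
Apply property (c) to the set of all pairs $(p,x)$ with $x$ critical, and include zero and the exceptional exponents of Theorem \ref{main} among the division points. The index of a continuous family of nonsingular forms is locally constant.
\finpf

\section{Equilibria on the sphere}
To apply Theorem \ref{main} to particles, we describe configurations by their Gram matrices. We recall the standard facts that we need.

\begin{lem}[Gram matrices] \label{gram}
Around each of its points, the set $\mathcal G_k$ of positive semidefinite $N\times N$ matrices of rank $k$ is the zero set of a polynomial map with surjective derivative. The map $Q\mapsto Q^TQ$ is a submersion from the $k\times N$ matrices of rank $k$ onto $\mathcal G_k$. Its fibers are the orbits of the orthogonal group, and the null space of its derivative at $Q$ is $\{AQ : A^T=-A\}$.
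\end{lem}

\pf
Each matrix in $\mathcal G_k$ has a positive definite principal $k\times k$ block $G_{11}$. Nearby, $\mathcal G_k$ is defined by the polynomial equations
\[
(\det G_{11})\big(G_{22}-G_{21}G_{11}^{-1}G_{12}\big) ~=~ 0,
\]
whose derivative with respect to $G_{22}$ is surjective. Thus $\dim\mathcal G_k=kN-\binom k2$. If $Q^TH+H^TQ=0$, then multiplying by a left inverse of $Q^T$ shows $H=AQ$ for some matrix $A$, which must then be skew-symmetric. The derivative therefore has the stated null space, and rank $kN-\binom k2$. Surjectivity and the description of the fibers are elementary.
\finpf

If an affine subspace is transversal to $\mathcal G_k$, then the local defining map still has surjective derivative on that subspace, and the submersion restricts to a submersion onto the intersection. Moreover, composing a function with a submersion preserves criticality in both directions, and the null space of the new Hessian is the inverse image of the null space of the old one.

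An {\em equilibrium} on the unit sphere $S^d\subset\R^{d+1}$ is a critical point of $E_s$ among $N$-tuples of distinct points. It is {\em nondegenerate} if the null space of the Hessian consists of the vectors $(Aq_1,\ldots,Aq_N)$ with $A$ skew-symmetric.

\begin{thm}[Riesz energy] \label{riesz}
Fix any integer $N\ge3$.
\begin{enumerate}
\item[{\rm (i)}]
For all but finitely many $s\ne0$, the following holds in every dimension $d$. There are finitely many equilibria on $S^d$ up to rotation, and each is nondegenerate as an equilibrium on the smallest great sphere containing it.
\item[{\rm (ii)}]
For all but finitely many $s>0$, every equilibrium on $S^2$ is nondegenerate.
\end{enumerate}
\end{thm}

\pf
The squared distances $x_{ij}=|q_i-q_j|^2=2-2G_{ij}$, for $i<j$, are affine coordinates on the space of symmetric matrices $G$ with unit diagonal. This space is transversal to $\mathcal G_k$, because the scalings $G\mapsto\Lambda G\Lambda$, for positive diagonal matrices $\Lambda$, preserve $\mathcal G_k$ and realize every variation of the diagonal. Hence the squared distances of those configurations of distinct unit vectors that span $\R^k$ form an algebraic manifold $M_k$.

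With unit weights and $p=-s/2$, we have $E_s=pf_p$. By Lemma \ref{gram} and the remarks following it, a configuration spanning $\R^k$ is an equilibrium on $S^{k-1}$ exactly when its vector $x$ is critical for $f_p$ on $M_k$, and the two notions of nondegeneracy agree. Any equilibrium on $S^d$ is also an equilibrium on the unit sphere of its span. Applying Theorem \ref{main} to $M_2,\ldots,M_N$ therefore proves (i).

For (ii), it remains to study equilibria lying on a great circle. Fix the cyclic order of the points, and use the angular gaps between neighbors as variables. Each term of the energy is the function $(2\sin(\theta/2))^{-s}$ evaluated at a sum $\theta$ of consecutive gaps. For $s>0$ this function is strictly convex on $(0,2\pi)$. Since each single gap occurs as such a sum, the energy is strictly convex in the gaps. The only equilibrium is therefore the regular polygon.

Reflection in the plane of the polygon splits the Hessian into a part tangent to the circle, covered by (i), and a vertical part. Denote the angles and distances between the vertices by $\theta_{ij}$ and $r_{ij}$. Along the curve $t\mapsto\big((1-t^2\xi_i^2)^{1/2}q_i,\,t\xi_i\big)_i$, the second derivative of the energy at $t=0$ is
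\[
s\sum_{i\ne j}r_{ij}^{-s-2}\big(\xi_i\xi_j-\xi_i^2\cos\theta_{ij}\big).
\]
This form is circulant, with eigenvalues
\[
\kappa_l(s) ~=~ s\sum_{j=1}^{N-1}\Big(2\sin\frac{\pi j}{N}\Big)^{-s-2}\Big(\cos\frac{2\pi jl}{N}-\cos\frac{2\pi j}{N}\Big)
\qquad (l \bmod N).
\]
The eigenvalues with $l=\pm1$ vanish, and correspond to the rotations that tilt the circle. For any other $l$ we have $\cos(2\pi l/N)\ne\cos(2\pi/N)$, so the two equal terms $j=1$ and $j=N-1$ dominate the sum as $s\to\infty$. Thus $\kappa_l(s)/s$ is a nontrivial real exponential sum, and so has finitely many real zeros. Discarding those zeros completes the proof.
\finpf

Corollary \ref{branches} now describes the whole bifurcation diagram qualitatively. Apart from finitely many values of $s>0$, the equilibria on $S^2$ form, up to rotation, finitely many analytic branches, each of constant Morse index.

\section{Example: central configurations}
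Our last application treats unequal weights. Given masses $m_1,\ldots,m_N>0$, consider configurations of distinct points $q_i\in\R^d$ satisfying
\[
\sum_i m_iq_i=0 \qquad\mbox{and}\qquad \sum_i m_i|q_i|^2=1 .
\]
The {\em central configurations} are the critical points on this manifold of the potential
\[
U_s(q) ~=~ \sum_{i<j}m_im_jr_{ij}^{-s}, \qquad\mbox{where}\quad r_{ij}=|q_i-q_j| .
\]
We define nondegeneracy modulo rotations as before.

\begin{thm}[Central configurations] \label{central}
For each $N\ge3$ there is a number $\beta(N)$ such that, for any positive masses, all but at most $\beta(N)$ exponents $s>0$ have the following properties.
\begin{enumerate}
\item[{\rm (i)}]
In every dimension, there are finitely many central configurations up to rotation, and each is nondegenerate within the subspace that it spans.
\item[{\rm (ii)}]
In the plane, every central configuration is nondegenerate.
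\end{enumerate}
\end{thm}

\pf
The squared distances $x_{ij}$ are linear coordinates for the Gram matrix of the vectors $q_i-q_N$ (for $i<N$), which has entries $(x_{iN}+x_{jN}-x_{ij})/2$. In these coordinates the normalization becomes
\[
\sum_{i<j}m_im_jx_{ij} ~=~ \sum_i m_i .
\]
This hyperplane misses the origin, so it is transversal to the cone of Gram matrices of rank $k$. By Lemma \ref{gram}, for each $k=1,\ldots,N-1$ the configurations spanning $\R^k$ give an algebraic manifold, depending semi-algebraically on the masses. With weights $m_im_j$ and $p=-s/2$ we have $U_s=pf_p$. Property (i), with a bound independent of the masses, now follows from Theorem \ref{main} as in the previous proof.

For (ii), it remains to study the directions perpendicular to a collinear central configuration $q_1<\cdots<q_N$. We use Conley's argument (see \cite{Pacella}), which works for every $s>0$. Define a linear map on $\R^N$ by
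\[
(\Gamma\xi)_i ~=~ \sum_{j\ne i}a_{ij}(\xi_i-\xi_j), \qquad\mbox{where}\quad a_{ij}=m_jr_{ij}^{-s-2}.
\]
This map is self-adjoint for the inner product weighted by the masses, and its range lies in the subspace $X=\{\xi:\sum_i m_i\xi_i=0\}$. The first-order conditions say $\Gamma q=\omega q$ for some scalar $\omega$. The Hessian splits by reflection in the line, and its perpendicular part is the form
\[
\xi ~\mapsto~ s\sum_i m_i\xi_i(\omega\xi-\Gamma\xi)_i \qquad (\xi\in X).
\]
The infinitesimal rotation corresponds to $\xi=q$. We must therefore show that $q$ spans the eigenspace of $\Gamma|_X$ for the eigenvalue $\omega$.

The differences $w_l=\xi_{l+1}-\xi_l$ are coordinates on $X$. In these coordinates, the off-diagonal $(i,l)$ entry of $\Gamma|_X$ is
\[
\sum_{j\le l}(a_{i+1,j}-a_{ij}) \quad (l<i), \qquad\qquad
\sum_{j>l}(a_{ij}-a_{i+1,j}) \quad (l>i).
\]
All these entries are negative, because $r^{-s-2}$ decreases with $r$. Hence, for large $t$, the map $tI-\Gamma|_X$ has a positive matrix. The eigenvector $q$ has positive coordinates, so by the Perron--Frobenius theorem it spans its eigenspace.
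\finpf

Exceptional exponents cannot be avoided: for Palmore's masses \cite{Palmore}, the Newtonian exponent $s=1$ is one of them. Nonetheless, whatever the masses, every exponent $s\ne1$ sufficiently close to $1$ makes the planar potential Morse, so the Morse inequalities apply there with no nondegeneracy hypothesis. In dimensions beyond those of Theorems \ref{riesz}(ii) and \ref{central}(ii), the directions perpendicular to the span of a configuration remain untreated. Those directions do not change the distances to first order, so the positive definite term in (\ref{hessian}) does not see them.

\end{document}
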